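\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thrm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem{rmk}{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\orb}{\operatorname{orb}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Hyperbolic quotients of quasi-projective groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
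Let $U$ be a smooth complex quasi-projective variety. We show that a homomorphism from $\pi_1(U)$ onto a non-elementary word-hyperbolic group either sends all loops around the boundary divisors to torsion elements or, modulo a finite normal subgroup, is induced by a map to a non-compact orbicurve. It follows that a hyperbolic group is quasi-projective if and only if it is projective or has a finite normal subgroup with quotient a free product of cyclic groups. The same holds for groups hyperbolic relative to proper virtually RFRS subgroups. The hyperbolic groups are not assumed to be linear or residually finite.

The main tool is a version of Totaro's theorem on three disjoint divisors for complete K\"ahler orbifolds.

There are two applications. The only torsion-free hyperbolic groups that occur as fundamental groups of complements of projective hypersurfaces are the free groups. A non-compact aspherical smooth quasi-projective surface with hyperbolic fundamental group is homotopy equivalent to a curve.
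\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Free quotients and pencils}

A group is called \emph{projective}, respectively \emph{quasi-projective}, if it is the fundamental group of a smooth connected complex variety of that kind. Serre's problem asks which groups these are. The special case of complements of plane curves goes back to Zariski.

The second class is much larger than the first. It contains free groups, braid groups and the groups of hyperplane arrangements, and the basic restrictions on projective groups, such as the evenness of $b_1$, fail in it. The free groups are accounted for by the following theorem.

\begin{thrm}[Arapura \cite{Ar}; see also \cite{Bau}, \cite{Cat}]\label{arapura}
Let $U$ be a smooth quasi-projective variety whose fundamental group surjects onto a non-abelian free group. Then $U$ admits a surjective morphism with connected general fibre onto a smooth curve of negative Euler characteristic.
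\end{thrm}

Other groups of negative curvature have been treated one family at a time. Cogolludo-Agust\'in and Elduque studied free products of cyclic groups \cite{CE}. Corlette and Simpson classified Zariski dense representations in $\operatorname{SL}_2(\CC)$ that are quasi-unipotent at infinity \cite{CS}. Friedl--Suciu \cite{FS} and Biswas--Mj \cite{BM} dealt with $3$-manifold groups.

These results rely on linear representations of the group or on the cohomology of its finite index subgroups. A general word-hyperbolic group need not have useful ones: it may have property (T), and it may fail to be residually finite \cite{OAI1}. For compact varieties there are also $L^2$ methods, which produce fibrations from the ends of infinite covers (\cite{Gr}, \cite{ABR}, \cite{NR}, \cite{DG}).

This leaves the following part of Serre's problem. \emph{Which hyperbolic groups are quasi-projective without being projective?} We answer this question completely.

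\subsection{Main results}

Throughout, ``hyperbolic'' means word-hyperbolic, and varieties are connected and defined over $\CC$.

\begin{mainthm}[Theorem \ref{classification}]\label{A}
A hyperbolic group $\Gamma$ is quasi-projective if and only if one of the following holds:
\begin{itemize}
\item[(i)] $\Gamma$ is projective;
\item[(ii)] $\Gamma$ has a finite normal subgroup whose quotient is a free product of finitely many cyclic groups.
\end{itemize}
The same is true if $\Gamma$ is hyperbolic relative to a finite collection of proper virtually RFRS subgroups.
\end{mainthm}

The RFRS condition is recalled in subsection \ref{groups}. Finitely generated abelian groups satisfy it virtually, so Theorem \ref{A} covers the non-abelian toral relatively hyperbolic groups. By Theorem \ref{A}, every restriction on projective groups applies to one-ended hyperbolic quasi-projective groups. For example, they are $1$-formal \cite{DGMS}, and all their finite index subgroups have even first Betti number.

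Theorem \ref{A} comes from a statement about arbitrary quotients. Write $U=X\setminus D$, where $X$ is smooth and projective and $D$ is a simple normal crossing divisor. A \emph{meridian} is a small loop around a component of $D$.

\begin{mainthm}[Theorem \ref{factorisation}]\label{B}
Let $\rho\colon\pi_1(U)\to G$ be a surjective homomorphism, and let $P\subsetneq G$ be a hyperbolically embedded, virtually RFRS subgroup. Suppose that $\rho$ sends some meridian to an element of $P$ of infinite order. Then there are a fibration $f\colon U\to\cC$ over a non-compact orbicurve and a finite normal subgroup $G_0\subset G$ such that $\pi_1(U)\to G/G_0$ factors through $f_*\colon\pi_1(U)\to\pi_1^{\orb}(\cC)$.
\end{mainthm}

If $G$ is a non-elementary subgroup of a hyperbolic group, every element of infinite order lies in such a subgroup $P$. So $\rho$ either comes from a curve, in the above sense, or extends to an orbifold compactification of $U$.

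Totaro \cite{Tot} proved that three disjoint connected divisors with proportional classes on a projective manifold are fibres of a map to a curve. We need a statement of this kind on an infinite cover of $U$. The intersection numbers below are taken against the $(n-2)$-nd power of the K\"ahler form.

\begin{mainthm}[Theorem \ref{three}]\label{C}
Let $M$ be a connected complete K\"ahler orbifold of dimension $n\ge2$. Let $S_1,S_2,S_3\subset M$ be pairwise disjoint compact connected hypersurfaces. Suppose that each $S_k$ supports a nonzero real divisor $E_k$ with $E_k\cdot E_k\ge0$. Then $S_3$ is the zero set of a holomorphic function defined in a neighbourhood of it.
\end{mainthm}

Our first application extends Theorem \ref{arapura} from free groups to all torsion-free hyperbolic groups when the compactification is simply connected. It solves Zariski's problem for this class of groups.

\begin{mainthm}[Theorem \ref{pencil}, Corollary \ref{zariski}]\label{D}
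Let $U$ be a dense Zariski open subset of a simply connected smooth projective variety. Every homomorphism from $\pi_1(U)$ to a torsion-free hyperbolic group either has cyclic image or factors through the map induced by a morphism $U\to\PP^1\setminus\{p_1,\dots,p_r\}$ with $r\ge3$.

In particular, a torsion-free hyperbolic group is the fundamental group of the complement of a hypersurface in a projective space if and only if it is free.
\end{mainthm}

The second application concerns aspherical surfaces. Compact ball quotients are aspherical and have hyperbolic fundamental groups. There are no comparable open surfaces.

\begin{mainthm}[Theorem \ref{aspherical}]\label{E}
A non-compact aspherical smooth quasi-projective surface with hyperbolic fundamental group is homotopy equivalent to a smooth curve.
\end{mainthm}

\begin{rmk}
The results have the following limits.
\begin{itemize}
\item Theorem \ref{A} reduces Serre's problem for hyperbolic groups to the compact case. It does not say which hyperbolic groups are projective.
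\item In Theorem \ref{B}, ``virtually RFRS'' cannot be replaced by ``residually finite'' or by ``nilpotent''. A neat non-uniform lattice in $\operatorname{PU}(2,1)$ is hyperbolic relative to Heisenberg groups, and the meridians of the toroidal compactification are elements of infinite order in these groups. The lattice is not virtually free.
\end{itemize}
\end{rmk}

\subsection{Strategy of the proof}

Meridians of two components of $D$ that meet can be chosen to commute. Since $P$ is almost malnormal, membership in $P$ therefore spreads along the boundary. This gives a connected divisor $S\subset D$ such that the whole fundamental group of a punctured neighbourhood of $S$ is mapped into $P$.

A finite index subgroup of $P$ has a real character that is nonzero on a power of the given meridian. The residues of this character define a nonzero divisor of square zero in a finite branched cover of a neighbourhood of $S$.

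We do not know that this finite cover extends over $U$, since $G$ may have no finite quotients. Instead we take the infinite cover of $U$ given by a free product of three conjugates of a deep subgroup of $P$. It has a partial compactification which is a complete K\"ahler orbifold and contains three disjoint copies of our divisor. Theorem \ref{C} shows that one copy moves. Hence $S$ moves in $X$ and is a fibre of a map to a curve.

The study of a compact divisor inside an infinite cover goes back to Nori's weak Lefschetz theorem \cite{Nori}. The use of two divisors to produce a function near a third follows Totaro \cite{Tot} and Pereira \cite{Per}. The cutoff argument that replaces the Hodge index theorem is of the kind used by Gromov \cite{Gr}.

\subsection{Organisation of the paper}

Section \ref{prelim} contains the background on orbifold compactifications, fibrations over curves and hyperbolically embedded subgroups. Theorem \ref{C} is proved in Section \ref{divisors}, Theorem \ref{B} in Section \ref{proofB} and Theorem \ref{A} in Section \ref{proofA}. The two applications occupy Section \ref{applications}.

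\section{Preliminaries}\label{prelim}

\subsection{Meridians and orbifold compactifications}\label{orbifolds}

Let $U=X\setminus D$, where $X$ is smooth and projective of dimension $n$ and $D=\bigcup D_i$ is a simple normal crossing divisor. We call $(X,D)$ a \emph{good compactification} of $U$. A \emph{meridian} of $D_i$ is the boundary of a small disc transverse to $D_i$ at a smooth point of $D$, joined to the base point by a path. The meridians of $D_i$ form a conjugacy class. All meridians together generate the kernel of the surjection $\pi_1(U)\to\pi_1(X)$.

For $m\ge1$ let $\cX_m$ be the orbifold with underlying space $X$ and multiplicity $m$ along every $D_i$. Where $D=\{z_1\cdots z_k=0\}$, it has the chart
\[
(w_1,\dots,w_n)\mapsto(w_1^m,\dots,w_k^m,w_{k+1},\dots,w_n).
\]
For a connected open set $V\subset X$, the group $\pi_1^{\orb}(\cX_m|_V)$ is the quotient of $\pi_1(V\setminus D)$ by the $m$-th powers of the meridians of $D\cap V$. So a covering of $V\setminus D$ on whose fibre these powers act trivially extends uniquely to an orbifold covering of $\cX_m|_V$.

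Algebraically, $\cX_m$ is a root stack, and the following result applies to it. Its proof uses a construction from \cite[Lemma 7.1]{OAI2}.

\begin{thrm}[Hu--Wu, {\cite[Lemma 6]{HW}}]\label{realisation}
The fundamental group of a smooth connected effective proper complex Deligne--Mumford stack with projective coarse space is the fundamental group of a smooth projective surface.
\end{thrm}

We normalise $d^c$ so that $dd^c\log|z|$ is the Dirac mass at $0\in\CC$. Let $s_i$ be a section of $\mathcal O(D_i)$ with divisor $D_i$. Choose Hermitian metrics such that $t_i:=-\log\|s_i\|^2\ge1$. If $\omega_X$ is a K\"ahler form on $X$ and $\delta>0$ is small, then
\[
\omega_0=\omega_X+\delta\sum_i dd^c\|s_i\|^{2/m}
\]
is a K\"ahler form on $\cX_m$. We shall use the standard metrics of Poincar\'e type.

\begin{lemma}\label{poincare}
Let $D'$ be a union of components of $D$ and put $\varphi=-\sum_{D_i\subset D'}\log t_i$. For all small $\varepsilon>0$, the form $\omega_0+\varepsilon\,dd^c\varphi$ is a complete K\"ahler form on $\cX_m\setminus D'$.
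\end{lemma}

\begin{proof}
We have $dd^c(-\log t_i)=d\log t_i\wedge d^c\log t_i-t_i^{-1}dd^ct_i$. Outside $D_i$, the form $dd^ct_i$ is the restriction of a smooth form on $X$. For small $\varepsilon$ this gives
\[
\omega_0+\varepsilon\,dd^c\varphi\ \ge\ \tfrac12\omega_0+\varepsilon\sum_{D_i\subset D'}d\log t_i\wedge d^c\log t_i .
\]
Thus the form is positive, and the proper function $-\varphi$ has bounded gradient.
\end{proof}

\subsection{Fibrations over curves}

By a \emph{fibration} we mean a surjective morphism $f\colon U\to C$ onto a smooth curve with connected general fibre. It need not be proper. To each point of $C$ attach the greatest common divisor of the multiplicities of the components of its fibre. This defines the \emph{orbifold base} $\cC$, and we also write $f\colon U\to\cC$. The next lemma is well known.

\begin{lemma}\label{exact}
For a general fibre $F$ of $f$ there is an exact sequence
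\[
\pi_1(F)\longrightarrow\pi_1(U)\xrightarrow{\ f_*\ }\pi_1^{\orb}(\cC)\longrightarrow1 .
\]
If $C$ is non-compact, $\pi_1^{\orb}(\cC)$ is the free product of the free group $\pi_1(C)$ and finitely many finite cyclic groups.
\end{lemma}

\begin{proof}
Over a dense Zariski open set $C^0\subset C$ the map $f$ is a topological fibre bundle. So $\pi_1(F)\to\pi_1(f^{-1}(C^0))\to\pi_1(C^0)\to1$ is exact. One obtains $\pi_1(U)$ from the middle group by killing the meridians of the components of the omitted fibres. The meridian of a component of multiplicity $e$ over $p$ maps to the $e$-th power of a loop around $p$. The quotient of $\pi_1(C^0)$ by these powers is $\pi_1^{\orb}(\cC)$. The last assertion is read off from the standard presentation of this group.
\end{proof}

\subsection{Hyperbolically embedded subgroups}\label{groups}

Hyperbolically embedded subgroups were introduced by Dahmani, Guirardel and Osin. We use only the properties and examples listed here.

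\begin{thrm}[{\cite[Proposition 4.33, Theorem 7.19]{DGO}}]\label{dgo}
Let $P$ be a hyperbolically embedded subgroup of $G$.
\begin{itemize}
\item[(i)] $P$ is almost malnormal: $P\cap gPg^{-1}$ is finite for every $g\notin P$.
\item[(ii)] There is a finite set $\Phi\subset P\setminus\{1\}$ such that, for every normal subgroup $Q$ of $P$ disjoint from $\Phi$, the normal closure of $Q$ in $G$ is a free product of conjugates of $Q$.
\end{itemize}
\end{thrm}

\begin{thrm}\label{examples}
\leavevmode
\begin{itemize}
\item[(i)] A loxodromic WPD element for an action of $G$ on a Gromov hyperbolic space lies in a virtually cyclic hyperbolically embedded subgroup of $G$ \textup{(\cite[Lemma 6.5, Theorem 6.8]{DGO})}. This applies to every element of infinite order when $G$ is a subgroup of a hyperbolic group.
\item[(ii)] Let $G$ be relatively hyperbolic. Each peripheral subgroup is hyperbolically embedded \textup{(\cite[Remark 4.26, Proposition 4.28]{DGO})}. An element of infinite order that is not conjugate into a peripheral subgroup lies in a virtually cyclic hyperbolically embedded subgroup \textup{(\cite[Corollary 1.7]{Os})}.
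\end{itemize}
\end{thrm}

\begin{df}[Agol \cite{Ag}]
A group $R$ is \emph{RFRS} if it has a chain of finite index normal subgroups $R=R_0\supset R_1\supset\cdots$ with trivial intersection such that each $R_{i+1}$ contains the kernel of $R_i\to H_1(R_i,\QQ)$.
\end{df}

The groups $\ZZ^r$ are RFRS, and every virtually RFRS group is residually finite.

\begin{lemma}\label{subgroup}
Let $P\subsetneq G$ be hyperbolically embedded and virtually RFRS, and let $a\in P$ have infinite order. There exist a finite index normal subgroup $Q\subset P$, a homomorphism $\chi\colon Q\to\RR$, a subgroup $K\subset G$ and elements $g_1,g_2,g_3\in G$ such that:
\begin{itemize}
\item[(i)] $\chi$ is nonzero on $Q\cap\langle a\rangle$;
\item[(ii)] $P\cap g_k^{-1}Kg_k=Q$ for $k=1,2,3$;
\item[(iii)] the double cosets $Kg_kP$ are pairwise distinct.
\end{itemize}
\end{lemma}

\begin{proof}
Let $R\subset P$ be an RFRS subgroup of finite index and let $b\ne1$ be a power of $a$ lying in $R$. There is an $i$ with $b\in R_i\setminus R_{i+1}$. Then $b$ is nonzero in $H_1(R_i,\QQ)$, so some $\chi\colon R_i\to\RR$ has $\chi(b)\ne0$. By residual finiteness, $P$ has a finite index normal subgroup $Q$ that is contained in $R_i$ and disjoint from the set $\Phi$ of Theorem \ref{dgo}. The restriction of $\chi$ to $Q$ satisfies (i).

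The normal closure of $Q$ in $G$ is a free product of conjugates of $Q$. If it had only one factor, the infinite group $Q$ would be normal in $G$. This is impossible, because $P$ is proper and almost malnormal. So two conjugates $Q'$ and $Q''$ of $Q$ generate their free product. Choose distinct $q_1,q_2,q_3\in Q''$. The groups $Q_k=q_kQ'q_k^{-1}$ generate their free product
\[
K=Q_1*Q_2*Q_3 .
\]
Write $Q_k=g_kQg_k^{-1}$. The group $K\cap g_kPg_k^{-1}$ contains and normalises $Q_k$. A nontrivial free factor is its own normaliser, and (ii) follows.

Suppose that $g_l\in\kappa g_kP$ with $\kappa\in K$. Then $\kappa Q_k\kappa^{-1}=Q_l$, since $P$ normalises $Q$. Distinct nontrivial free factors of $K$ are not conjugate in $K$, so $k=l$.
\end{proof}

\section{Three disjoint divisors}\label{divisors}

\subsection{The compact case}

The model for this section is the following theorem. We shall also use it directly in subsection \ref{endproof}.

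\begin{thrm}[Totaro, {\cite[Theorem 2.1]{Tot}}]\label{totaro}
Let $X$ be a smooth projective variety. Let $Z_0,Z_1,Z_2$ be nonzero connected effective divisors that are pairwise disjoint and whose classes lie on a line in $H^2(X,\QQ)$. Then there is a morphism with connected fibres from $X$ onto a smooth curve such that each $Z_k$ is a positive rational multiple of a fibre.
\end{thrm}

\subsection{Intersection numbers}

Let $(M,\omega)$ be a K\"ahler orbifold of dimension $n\ge2$. Its underlying space is a normal complex space and a rational homology manifold. Hypersurfaces, divisors and integrals refer to this space. Every divisor is $\QQ$-Cartier in a neighbourhood of a given compact set.

Let $F$ be a real divisor on an open set $W\subset M$, with class $[F]\in H^2(W,\RR)$. Let $E=\sum e_iC_i$ be a real divisor with compact support in $W$. We put
\[
F\cdot E=\sum_i e_i\int_{C_i}[F]\smile[\omega]^{n-2}.
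\]
This pairing has the usual properties.
\begin{itemize}
\item[(I1)] $F\cdot E=0$ if the supports are disjoint or if $[F]=0$. The latter holds when $F$ is the divisor of a holomorphic function.
\item[(I2)] Let $F$ be effective, and let $C$ be a compact irreducible hypersurface that is not a component of $F$. Then $F\cdot C\ge0$, with equality only if $F$ and $C$ are disjoint.
\item[(I3)] If $F$ has compact support, the Poincar\'e--Lelong formula writes its current of integration as
\[
\delta_F=\theta_F+dd^c\psi_F .
\]
Here $\theta_F$ is a smooth closed real $(1,1)$-form, and $\psi_F$ is smooth outside the support of $F$ and has logarithmic poles along it. Both can be chosen with compact support, by giving the defining sections norm one outside a compact set. Then $F\cdot E=\int_M\theta_F\wedge\theta_E\wedge\omega^{n-2}$, so the pairing is symmetric on compactly supported divisors.
\end{itemize}

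The next statement is a form of Zariski's lemma.

\begin{lemma}\label{zariskilemma}
Let $S\subset M$ be a compact connected hypersurface that supports a nonzero real divisor $E$ with $E\cdot E\ge0$. Let $h\not\equiv0$ be a holomorphic function on a connected neighbourhood of $S$ that vanishes on $S$. Then $h^{-1}(0)=S$ in a smaller neighbourhood.
\end{lemma}

\begin{proof}
Let $C_i$ be the components of $S$. Write $\dv h=Z+R$, where $Z=\sum z_iC_i$ with all $z_i>0$, and $R$ is effective and has no component in $S$. By (I1), $Z\cdot C_i=-R\cdot C_i$. Write $E=\sum x_iz_iC_i$. Then
\[
E\cdot E=-\sum_i x_i^2z_i\,(R\cdot C_i)-\sum_{i<j}(x_i-x_j)^2z_iz_j\,(C_i\cdot C_j).
\]
By (I2), every term of both sums is nonnegative. Since $E\cdot E\ge0$, they all vanish. As $S$ is connected, the second sum shows that all $x_i$ are equal, and they are nonzero because $E\neq0$. The first sum now gives $R\cdot C_i=0$ for all $i$. So $R$ is disjoint from $S$.
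\end{proof}

\subsection{The complete case}

\begin{lemma}\label{potential}
Let $(M,\omega)$ be a connected complete K\"ahler orbifold of dimension $n\ge2$. Let $F$ be a compactly supported real divisor with $\int_F\omega^{n-1}=0$ and $F\cdot F\ge0$. Then there is a smooth real function $v$ on $M$ with $dd^c(\psi_F-v)=\delta_F$.
\end{lemma}

\begin{proof}
Write $\theta=\theta_F$. The hypotheses say that
\[
\int_M\theta\wedge\omega^{n-1}=0,\qquad\int_M\theta^2\wedge\omega^{n-2}\ge0 .
\]

\textbf{Step 1.} \textit{A Poisson equation.} Let $\mathcal H$ be the space of real functions $\phi\in W^{1,2}_{\mathrm{loc}}(M)$ with $d\phi\in L^2$, taken modulo constants. Give it the inner product $\int d\phi\wedge d^c\phi'\wedge\omega^{n-1}$. On any connected finite union of relatively compact coordinate balls, the Poincar\'e inequality bounds the $L^2$ distance from $\phi$ to the constants by a multiple of $\|d\phi\|_{L^2}$. It follows that $\mathcal H$ is a Hilbert space. It also follows that the functional $\phi\mapsto\int\phi\,\theta\wedge\omega^{n-1}$, which vanishes on constants, is bounded on $\mathcal H$.

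By the Riesz theorem there is $v\in\mathcal H$ with
\[
\int_M d\phi\wedge d^cv\wedge\omega^{n-1}=\int_M\phi\,\theta\wedge\omega^{n-1}\qquad\text{for all }\phi\in\mathcal H .
\]
Taking $\phi$ smooth with compact support, we find $(\theta+dd^cv)\wedge\omega^{n-1}=0$. Elliptic regularity in the orbifold charts shows that $v$ is smooth.

\textbf{Step 2.} \textit{The form $\beta=\theta+dd^cv$ vanishes.} This is a closed real primitive $(1,1)$-form. Hence $\beta^2\wedge\omega^{n-2}=-c|\beta|^2\,d\mathrm{vol}$ for a constant $c>0$.

Let $B$ be a compact set containing the support of $\theta$, and let $\epsilon>0$. Put
\[
\eta=\max\{0,\,1-\epsilon\operatorname{dist}(\cdot,B)\}.
\]
This function is $\epsilon$-Lipschitz, and it has compact support because $M$ is complete. By Stokes' theorem,
\begin{align*}
-c\|\eta\beta\|_{L^2}^2
&=\int_M\theta\wedge\beta\wedge\omega^{n-2}+\int_M\eta^2\,dd^cv\wedge\beta\wedge\omega^{n-2}\\
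&=\int_M\theta^2\wedge\omega^{n-2}-2\int_M\eta\,d\eta\wedge d^cv\wedge\beta\wedge\omega^{n-2}\\
&\ge-c'\epsilon\,\|dv\|_{L^2}\,\|\eta\beta\|_{L^2},
\end{align*}
where $c'$ depends only on $n$. So $\|\beta\|_{L^2(B)}\le(c'/c)\,\epsilon\,\|dv\|_{L^2}$. Since $\epsilon$ and $B$ are arbitrary, $\beta=0$. Thus $dd^c(\psi_F-v)=\delta_F-\theta-dd^cv=\delta_F$.
\end{proof}

\begin{thrm}\label{three}
Let $M$ be a connected complete K\"ahler orbifold of dimension $n\ge2$. Let $S_1,S_2,S_3\subset M$ be pairwise disjoint compact connected hypersurfaces. Suppose that each $S_k$ supports a nonzero real divisor $E_k$ with $E_k\cdot E_k\ge0$. Then $S_3$ is the zero set of a holomorphic function defined in a neighbourhood of it.
\end{thrm}

\begin{proof}
Choose $(a_1,a_2)\ne(0,0)$ such that $F=a_1E_1+a_2E_2$ satisfies $\int_F\omega^{n-1}=0$. Then $F\ne0$ and $F\cdot F\ge0$. Let $v$ be given by Lemma \ref{potential} and put $u=\psi_F-v$. The function $u$ is pluriharmonic on the connected set $M\setminus(S_1\cup S_2)$. It is unbounded there, because $\psi_F$ has poles. Being real analytic, it is not constant on any nonempty open set.

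By the maximum principle, $u$ is constant on the compact connected analytic set $S_3$. We may assume that $u|_{S_3}=0$. In an orbifold chart centred at $x\in S_3$ there is a unique holomorphic germ $h_x$ with $\operatorname{Re}h_x=u$ and $h_x(x)=0$. By uniqueness it is invariant under the local group.

On the germ of $S_3$ at $x$ the function $h_x$ has zero real part, so it vanishes there. Hence the germ of $h_x$ at any nearby point $y\in S_3$ is $h_y$. The germs $h_x$ therefore define a holomorphic function $h$ on a connected neighbourhood of $S_3$. It vanishes on $S_3$, and it is not identically zero since $\operatorname{Re}h=u$. Now apply Lemma \ref{zariskilemma}.
\end{proof}

\section{Meridians of infinite order}\label{proofB}

In this section we prove the following more precise form of Theorem \ref{B}.

\begin{thrm}\label{factorisation}
Let $(X,D)$ be a good compactification of $U$. Let $\rho\colon\pi_1(U)\to G$ be surjective, and let $P\subsetneq G$ be hyperbolically embedded and virtually RFRS. Suppose that $\rho$ sends some meridian to an element of $P$ of infinite order. Then there is a morphism $f\colon X\to\overline C$ with connected fibres onto a smooth projective curve such that:
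\begin{itemize}
\item[(i)] one fibre of $f$ is contained in $D$, so that $C=f(U)$ is non-compact;
\item[(ii)] if $\cC$ is the orbifold base of $f|_U\colon U\to C$, the kernel of $\pi_1(U)\to\pi_1^{\orb}(\cC)$ has finite image in $G$.
\end{itemize}\end{thrm}

If $X$ is a curve we take $f$ to be the identity. From now on $n=\dim X\ge2$. We write $\wt U\to U$ for the connected Galois cover defined by $\rho$, with $G$ acting on the left. Let $D_\infty\subset D$ be the union of the components whose meridians have infinite order in $G$.

\subsection{A connected piece of the boundary}

Consider the union of those components of $D_\infty$ whose meridians are sent by $\rho$ into conjugates of $P$. It is nonempty by hypothesis. Let $S$ be one of its connected components.

\begin{lemma}\label{cluster}
There is a connected open neighbourhood $N$ of $S$ in $X$ such that $\rho$ maps $\pi_1(N\setminus D)$ into a conjugate of $P$, and $N\cap D_\infty=S$.
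\end{lemma}

\begin{proof}
Let $\mathcal L$ be the sheaf of sets on $X$ whose sections over $V$ are the continuous sections of the covering $P\backslash\wt U\to U$ over $V\cap U$. For $x\in S$, take a small coordinate polydisc $B$ adapted to $D$. The stalk $\mathcal L_x$ is the set of fixed points, in the coset space of $P$, of the image $L\subset G$ of $\pi_1(B\setminus D)$.

The group $L$ is abelian. By the definition of $S$, it contains an element of infinite order that fixes some coset. By almost malnormality, this element fixes exactly one coset. That coset is then fixed by all of $L$, and it is the only fixed point of $L$. So every stalk of $\mathcal L|_S$ is a single point, and $\mathcal L|_S$ has a global section.

A section of a sheaf over a closed subset of a metrisable space extends to an open neighbourhood $N$, which we may take to be connected. Then $N\setminus D$ is connected, and $P\backslash\wt U\to U$ has a section over it. This is the first assertion.

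In particular, a component of $D_\infty$ that meets $S$ has a meridian that is sent into a conjugate of $P$. Such a component is contained in $S$. So $S$ is a connected component of $D_\infty$, and the second assertion holds after shrinking $N$.
\end{proof}

Put $N^*=N\setminus D$. By Lemma \ref{cluster}, the preimage of $N^*$ in $\wt U$ has a component $\wt N^*$ whose stabiliser $A$ is contained in $P$. Taking base points in $N^*$ and $\wt N^*$, we identify $A$ with the image of $\pi_1(N^*)$.

Fix a meridian $\gamma\in\pi_1(N^*)$ of a component of $S$, and let $a\in A$ be its image. It has infinite order. Let $Q$, $\chi$, $K$ and $g_1,g_2,g_3$ be given by Lemma \ref{subgroup} for this element $a$. Finally, fix an integer $m\ge1$ divisible by $[P:Q]$ and by the order in $G$ of every meridian that has finite order in $G$. We write $\cX=\cX_m$.

\subsection{A divisor of square zero}

Consider the finite connected Galois cover
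\[
\wh N^*=(A\cap Q)\backslash\wt N^*\longrightarrow N^* .
\]
Its group embeds in $P/Q$, so its degree divides $m$. It therefore extends to a finite orbifold covering $p\colon\wh N\to\cX|_N$. The hypersurface $p^{-1}(S)$ is compact.

\begin{lemma}\label{null}
Some connected component $\wh S$ of $p^{-1}(S)$ supports a nonzero real divisor $\wh E$ such that $\wh E\cdot\wh E=0$ for every K\"ahler form on $\wh N$.
\end{lemma}

\begin{proof}
The composition $\pi_1(\wh N^*)\to A\cap Q\xrightarrow{\chi}\RR$ is a class $\xi\in H^1(\wh N^*,\RR)$. Since $\wh N$ is an oriented rational homology manifold, duality identifies $H^2(\wh N,\wh N^*;\RR)$ with the space of real divisors supported on $p^{-1}(D)$. In the exact sequence
\[
H^1(\wh N^*,\RR)\longrightarrow H^2(\wh N,\wh N^*;\RR)\longrightarrow H^2(\wh N,\RR),
\]
the second map sends a divisor to its class. Up to a global sign, the first map sends $\xi$ to the residue divisor
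\[
E=\sum_C\xi(\mu_C)\,C .
\]
Here $C$ runs over the irreducible components of $p^{-1}(D)$, and $\mu_C$ is a small loop around a general point of $C$. By exactness, $[E]=0$.

If $C$ lies over $D_j$, then $\mu_C$ projects to a positive power of a meridian of $D_j$. If $D_j\not\subset S$, this meridian has finite order in $G$, because $N\cap D_\infty=S$. Hence $\xi(\mu_C)=0$. So $E$ is supported on $p^{-1}(S)$.

Let $r\ge1$ be minimal with $a^r\in Q$. The loop $\gamma^r$ lifts to a loop $\mu_C$ around a component $C$ of $p^{-1}(S)$, and $\xi(\mu_C)=\chi(a^r)\ne0$. Let $\wh S$ be the connected component of $p^{-1}(S)$ that contains $C$, and let $\wh E$ be the part of $E$ supported on it. Then $\wh E\neq0$, and $\wh E\cdot\wh E=E\cdot\wh E=0$ by (I1).
\end{proof}

\subsection{A partial compactification of an infinite cover}

\begin{prop}\label{partial}
There is a connected complete K\"ahler orbifold $M$ containing three pairwise disjoint open subsets, each isomorphic to $\wh N$.
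\end{prop}

\begin{proof}
\textbf{Step 1.} \textit{The cover.} Let $U_K=K\backslash\wt U$. The components of the preimage of $N^*$ in $U_K$ correspond to the double cosets $KgA$. The component attached to $g$ is isomorphic over $N^*$ to $(A\cap g^{-1}Kg)\backslash\wt N^*$. Since $A\subset P$, parts (ii) and (iii) of Lemma \ref{subgroup} show that $g_1,g_2,g_3$ give three distinct components, each isomorphic to $\wh N^*$.

\textbf{Step 2.} \textit{The orbifold.} By the choice of $m$, the covering $U_K\to U$ extends to a connected orbifold covering $M_0\to\cX\setminus D_\infty$. The three components of Step 1 extend to three distinct components of the preimage of $N\setminus S$ in $M_0$. By uniqueness of extensions, each is isomorphic to $\wh N\setminus p^{-1}(S)$.

Glue three copies $N_1,N_2,N_3$ of $\wh N$ to $M_0$ along these open sets, and call the result $M$. The projections combine to a map $q\colon M\to\cX$, which is a local isomorphism on orbifold charts. The set $T=M\setminus M_0$ is compact, since it consists of three copies of $p^{-1}(S)$.

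The space $M$ is Hausdorff. Indeed, $q$ separates the points of $T$ from those of $M_0$, and the sets $N_k$ are open and pairwise disjoint. So $M$ is a connected complex orbifold.

\textbf{Step 3.} \textit{The metric.} Let $\omega_0$ and $\varphi$ be as in Lemma \ref{poincare}, with $D'=D_\infty$. Choose a smooth compactly supported function $\zeta$ on $M$ that equals $1$ near $T$. Then $(1-\zeta)q^*\varphi$ extends by zero to a smooth function on $M$. Put
\[
\omega=q^*\omega_0+\varepsilon\,dd^c\big((1-\zeta)\,q^*\varphi\big).
\]
For small $\varepsilon>0$ this form is positive on the compact support of $\zeta$. Outside that support it equals $q^*(\omega_0+\varepsilon\,dd^c\varphi)$. The latter form is a complete K\"ahler form on $M_0$, by Lemma \ref{poincare} and because $M_0\to\cX\setminus D_\infty$ is a covering. So $\omega$ is a K\"ahler form on $M$.

It remains to check completeness. Let $B$ be a compact neighbourhood of the support of $\zeta$. A Cauchy sequence with infinitely many terms in $B$ converges. Any other Cauchy sequence eventually stays at a fixed positive distance from the support of $\zeta$. It is then a Cauchy sequence for the complete metric on $M_0$, and it converges as well.
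\end{proof}

\subsection{End of the proof}\label{endproof}

\begin{proof}[Proof of Theorem \ref{factorisation}]
By Lemma \ref{null} and Proposition \ref{partial}, the three copies of $\wh S$ in $M$ satisfy the hypotheses of Theorem \ref{three}. So there is a holomorphic function $h$ on an open neighbourhood $W_0$ of $\wh S$ in $\wh N$ with $h^{-1}(0)=\wh S$.

We first push $h$ down to $X$. Shrink $W_0$ so that it is relatively compact in $\wh N$ and its boundary is disjoint from $p^{-1}(S)$. Choose a connected open neighbourhood $N'\subset N$ of $S$ that is disjoint from $p(\partial W_0)$. Then $W=W_0\cap p^{-1}(N')$ is open and closed in $p^{-1}(N')$, so $W\to N'$ is finite and surjective. The norm $H$ of $h|_W$ is a holomorphic function on $N'$. Its zero set is $p(\wh S)=p(W\cap p^{-1}(S))=S$, where we have chosen $W_0$ to miss the other components of $p^{-1}(S)$.

Let $V$ be an open neighbourhood of $S$ with compact closure in $N'$. The function $|H|$ has a positive minimum on $\partial V$. Hence, for small $t\neq0$, the divisor of $H-t$ in $V$ is nonempty and compact. Let $Z_0=\dv H$. Let $Z_1$ and $Z_2$ be connected components, with their multiplicities, of these divisors for two different small nonzero values of $t$.

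The $Z_k$ are pairwise disjoint connected effective divisors on $X$, and each is principal in a neighbourhood of its support. So $Z_k\cdot Z_l=0$ for all $k,l$, with respect to a K\"ahler form on $X$. By the Hodge index theorem their classes are proportional. Theorem \ref{totaro} gives a morphism $f\colon X\to\overline C$ with connected fibres such that $S$ is the support of a fibre. This proves (i).

Since $f$ is proper, all fibres close to $S$ lie in $N$. In particular, $N^*$ contains a general fibre $F$ of the fibration $f|_U$. By Lemma \ref{exact}, the image $G_0$ of $\pi_1(F)$ in $G$ is the image of the kernel of $\pi_1(U)\to\pi_1^{\orb}(\cC)$. It is normal in $G$ because $\rho$ is surjective. By Lemma \ref{cluster} it lies in a conjugate of $P$, hence in all of them. For $g\notin P$ we get $G_0\subset P\cap gPg^{-1}$, which is finite. This proves (ii).
\end{proof}

\section{Hyperbolic quasi-projective groups}\label{proofA}

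\begin{thrm}\label{classification}
Let $\Gamma$ be hyperbolic, or more generally hyperbolic relative to a finite collection of proper virtually RFRS subgroups. Then $\Gamma$ is quasi-projective if and only if it is projective or has a finite normal subgroup whose quotient is a free product of finitely many cyclic groups.
\end{thrm}

\begin{proof}
Suppose that $\Gamma=\pi_1(U)$, and choose a good compactification $(X,D)$ of $U$.

\emph{Case 1.} All meridians have finite order. Let $m$ be a common multiple of these orders. Then $\Gamma=\pi_1^{\orb}(\cX_m)$, and $\Gamma$ is projective by Theorem \ref{realisation}.

\emph{Case 2.} Some meridian $a$ has infinite order. If $\Gamma$ is virtually cyclic, it has a finite normal subgroup with quotient $\ZZ$ or $\ZZ/2*\ZZ/2$. Otherwise, Theorem \ref{examples} shows that a conjugate of $a$ lies in a proper hyperbolically embedded subgroup which is peripheral or virtually cyclic. In both cases this subgroup is virtually RFRS. Apply Theorem \ref{factorisation} to the identity of $\Gamma$. We get a surjection with finite kernel from $\Gamma$ onto the group of a non-compact orbicurve. By Lemma \ref{exact}, that group is a free product of finitely many cyclic groups.

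For the converse, only the second alternative needs an argument. Let $\Gamma_0\subset\Gamma$ be a finite normal subgroup such that $\Lambda=\Gamma/\Gamma_0$ is a free product of finitely many cyclic groups. Then $\Lambda$ is the group of a non-compact orbicurve. This orbicurve is the quotient of a smooth curve $C'$ by a finite group $H$, because $\Lambda$ is virtually free. By a theorem of Serre \cite{Ser}, $H$ acts freely on a simply connected smooth projective variety $Y$. So $\Lambda=\pi_1((C'\times Y)/H)$ is quasi-projective.

The group $\Gamma$ is also virtually free, so it has a finite quotient $H'$ into which $\Gamma_0$ injects. Then $\Gamma$ embeds with finite index in $\Lambda\times H'$. This product is quasi-projective, again by Serre's theorem. Hence so is $\Gamma$, by passing to a finite \'etale cover.
\end{proof}

The same argument gives a statement that applies to every quasi-projective group.

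\begin{cor}
If $\pi_1(U)$ is not virtually free, then no meridian is a loxodromic WPD element for any action of $\pi_1(U)$ on a Gromov hyperbolic space.
\end{cor}

\begin{proof}
Combine Theorem \ref{examples}(i), Theorem \ref{factorisation} and Lemma \ref{exact}.
\end{proof}

\section{Applications}\label{applications}

\subsection{Complements of hypersurfaces}

\begin{thrm}\label{pencil}
Let $U$ be a dense Zariski open subset of a simply connected smooth projective variety. Let $\rho$ be a homomorphism from $\pi_1(U)$ to a torsion-free hyperbolic group, with non-cyclic image. Then there is a fibration $f\colon U\to C=\PP^1\setminus\{p_1,\dots,p_r\}$ with $r\ge3$ such that $\rho$ factors through $f_*\colon\pi_1(U)\to\pi_1(C)$.
\end{thrm}

\begin{proof}
Let $G$ be the image of $\rho$. It is torsion-free and not cyclic, so it is not virtually cyclic. Let $(X,D)$ be a good compactification of $U$. The fundamental group is a birational invariant of smooth projective varieties, so $X$ is simply connected. Hence the meridians generate $\pi_1(U)$.

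Some meridian therefore has a nontrivial image in $G$, and this image has infinite order. By Theorem \ref{examples}(i), we may apply Theorem \ref{factorisation}. As $G$ has no nontrivial finite subgroups, $\rho$ factors through $\pi_1^{\orb}(\cC)$. It kills the torsion elements of this group, so it factors through $\pi_1(C)$.

The curve $\overline C$ is rational because $X$ is simply connected. At least three of its points are missing from $C$, because $G$ is not cyclic.
\end{proof}

\begin{cor}\label{zariski}
A torsion-free hyperbolic group is the fundamental group of the complement of a hypersurface $Z\subset\PP^n$ if and only if it is free. If $Z$ is irreducible, every homomorphism from $\pi_1(\PP^n\setminus Z)$ to a torsion-free hyperbolic group is trivial.
\end{cor}

\begin{proof}
Put $U=\PP^n\setminus Z$. Suppose that $\pi_1(U)$ is torsion-free and hyperbolic. If it is cyclic, it is free. Otherwise Theorem \ref{pencil} shows that the identity of $\pi_1(U)$ factors through a surjection onto a free group, and this surjection is then an isomorphism. Conversely, the complement of $r+1$ concurrent lines in $\PP^2$ has a free fundamental group of rank $r$.

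If $Z$ is irreducible, $H_1(U,\ZZ)$ is finite. So $\pi_1(U)$ has no nontrivial free quotient, and the second assertion follows from Theorem \ref{pencil}.
\end{proof}

\subsection{Aspherical surfaces}

\begin{thrm}\label{aspherical}
Let $U$ be a non-compact aspherical smooth quasi-projective surface such that $\Gamma=\pi_1(U)$ is hyperbolic. Then $U$ is homotopy equivalent to a smooth curve.
\end{thrm}

\begin{proof}
The group $\Gamma$ is torsion-free, since it has a finite-dimensional classifying space. If it is free, there is nothing to prove. Assume that it is not free. Then it is not virtually cyclic.

Let $(X,D)$ be a good compactification of $U$. If some meridian were nontrivial, Theorem \ref{factorisation} would make $\Gamma$ a torsion-free free product of cyclic groups, that is, a free group. So all meridians are trivial, and $\Gamma=\pi_1(X)$.

Let $\wt X$ be the universal cover of $X$, and let $\wt D$ and $\wt U$ be the preimages of $D$ and $U$. Then $\wt U$ is the universal cover of $U$, so it is contractible. In the rest of the proof, homology and cohomology have rational coefficients.

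\textbf{Step 1.} \textit{The cohomology of $\wt D$.} For $k\ge2$, duality gives $\Gamma$-equivariant isomorphisms
\[
H_k(\wt X)\simeq H_k(\wt X,\wt U)\simeq H^{4-k}_c(\wt D).
\]
An infinite projective group has one end (\cite{Gr}, \cite{ABR}; see \cite[Chapter 4]{ABCKT}). Hence $H_4(\wt X)=0$ and $H_3(\wt X)\simeq H^1_c(\wt X)=0$. It follows that $H^0_c(\wt D)=H^1_c(\wt D)=0$.

The irreducible components $\wt D_\alpha$ of $\wt D$ are smooth Riemann surfaces. The long exact sequence of the normalisation of $\wt D$ now shows that $H^1_c(\wt D_\alpha)=0$ for all $\alpha$, and that the map
\[
\partial\colon\bigoplus_\alpha H^0_c(\wt D_\alpha)\longrightarrow\bigoplus_{\text{nodes of }\wt D}\QQ
\]
is an isomorphism. Here $\partial$ takes the difference of the values on the two branches at each node, the branches being ordered by an ordering of the components of $D$. The same sequence identifies $H_2(\wt X)\simeq H^2_c(\wt D)$ with the permutation module on the set of components $\wt D_\alpha$.

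\textbf{Step 2.} \textit{A surface subgroup.} Suppose that all $\wt D_\alpha$ are compact. Their stabilisers are finite, hence trivial. Taking $\Gamma$-coinvariants of $\partial$, we find that the coboundary map of the dual graph of $D$ is an isomorphism. This is false, because that graph is finite and nonempty and the constant cochains lie in the kernel.

So some $\wt D_\alpha$ is non-compact. It has $H_1(\wt D_\alpha)\simeq H^1_c(\wt D_\alpha)=0$, so it is contractible. Its stabiliser $\Gamma_1$ acts freely on it, and the quotient is a component of $D$. Thus $\Gamma_1$ is the fundamental group of a compact Riemann surface of positive genus. By Step 1, $\Gamma_1$ fixes a nonzero vector of $H_2(\wt X)$.

\textbf{Step 3.} \textit{The subgroup $\Gamma_1$ has finite index.} Put $X_1=\Gamma_1\backslash\wt X$, and consider the spectral sequence
\[
E^2_{i,j}=H_i(\Gamma_1,H_j(\wt X))\ \Longrightarrow\ H_{i+j}(X_1).
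\]
Its terms vanish unless $i\le2$ and $j\in\{0,2\}$, so all its differentials are zero. By Poincar\'e duality for $\Gamma_1$,
\[
H_4(X_1)\simeq H_2(\Gamma_1,H_2(\wt X))\simeq H_2(\wt X)^{\Gamma_1}\ne0 .
\]
So the connected $4$-manifold $X_1$ is compact, and $\Gamma_1$ has finite index in $\Gamma$.

A torsion-free group containing an infinite closed surface group with finite index is itself the group of a closed aspherical surface. Such a group has $b_1>0$. Since $\Gamma=\pi_1(X)$, the hard Lefschetz theorem shows that the cup product on $H^1(\Gamma)$ is nonzero. So the surface is orientable, and $U$ is homotopy equivalent to a smooth projective curve.
\end{proof}

\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{ABCKT}

\bibitem[Ag]{Ag} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008), 269--284.

\bibitem[ABCKT]{ABCKT} J. Amor\'os, M. Burger, K. Corlette, D. Kotschick and D. Toledo, \emph{Fundamental groups of compact K\"ahler manifolds}, Math. Surveys Monogr. 44, Amer. Math. Soc., 1996.

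\bibitem[Ar]{Ar} D. Arapura, \emph{Geometry of cohomology support loci for local systems. I}, J. Algebraic Geom. 6 (1997), 563--597.

\bibitem[ABR]{ABR} D. Arapura, P. Bressler and M. Ramachandran, \emph{On the fundamental group of a compact K\"ahler manifold}, Duke Math. J. 68 (1992), 477--488.

\bibitem[Bau]{Bau} I. Bauer, \emph{Irrational pencils on non-compact algebraic manifolds}, Internat. J. Math. 8 (1997), 441--450.

\bibitem[BM]{BM} I. Biswas and M. Mj, \emph{Quasiprojective three-manifold groups and complexification of three-manifolds}, arXiv:1402.6418.

\bibitem[Cat]{Cat} F. Catanese, \emph{Fibred K\"ahler and quasi-projective groups}, Adv. Geom., special issue (2003), S13--S27.

\bibitem[CE]{CE} J. I. Cogolludo-Agust\'in and E. Elduque, \emph{Quasi-projective varieties whose fundamental group is a free product of cyclic groups}, arXiv:2210.17282.

\bibitem[CS]{CS} K. Corlette and C. Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008), 1271--1331.

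\bibitem[DGO]{DGO} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017), no. 1156.

\bibitem[DGMS]{DGMS} P. Deligne, P. Griffiths, J. Morgan and D. Sullivan, \emph{Real homotopy theory of K\"ahler manifolds}, Invent. Math. 29 (1975), 245--274.

\bibitem[DG]{DG} T. Delzant and M. Gromov, \emph{Cuts in K\"ahler groups}, in: Infinite groups: geometric, combinatorial and dynamical aspects, Progr. Math. 248, Birkh\"auser, 2005, 31--55.

\bibitem[FS]{FS} S. Friedl and A. I. Suciu, \emph{K\"ahler groups, quasi-projective groups and $3$-manifold groups}, J. Lond. Math. Soc. 89 (2014), 151--168.

\bibitem[Gr]{Gr} M. Gromov, \emph{Sur le groupe fondamental d'une vari\'et\'e k\"ahl\'erienne}, C. R. Acad. Sci. Paris S\'er. I Math. 308 (1989), 67--70.

\bibitem[HW]{HW} W. Hu and P. Wu, \emph{Projective surfaces with infinite fundamental group and trivial profinite completion}, arXiv:2611.17847.

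\bibitem[NR]{NR} T. Napier and M. Ramachandran, \emph{Structure theorems for complete K\"ahler manifolds and applications to Lefschetz type theorems}, Geom. Funct. Anal. 5 (1995), 809--851.

\bibitem[No]{Nori} M. V. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983), 305--344.

\bibitem[OAI1]{OAI1} OpenAI, \emph{A torsion-free hyperbolic group that is not residually finite}, preprint, September 2026.

\bibitem[OAI2]{OAI2} OpenAI, \emph{A projective fourfold with large fundamental group and non-Stein universal cover}, preprint, October 2026.

\bibitem[Os]{Os} D. Osin, \emph{Elementary subgroups of relatively hyperbolic groups and bounded generation}, Internat. J. Algebra Comput. 16 (2006), 99--118.

\bibitem[Per]{Per} J. V. Pereira, \emph{Fibrations, divisors and transcendental leaves}, J. Algebraic Geom. 15 (2006), 87--110.

\bibitem[Ser]{Ser} J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, in: Symposium internacional de topolog\'ia algebraica, Mexico City, 1958, 24--53.

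\bibitem[Tot]{Tot} B. Totaro, \emph{The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. 48 (2000), 611--624.

\end{thebibliography}

\end{document}
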